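\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\m}{\mathcal M}
\newcommand{\fm}{\mathfrak M}
\newcommand{\fa}{\mathfrak A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\F}{\mathbb F_2}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\Fix}{\operatorname{Fix}}
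\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the universal theories of II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The universal theory of a II$_1$ factor is known to be uncomputable when the factor is Connes embeddable and when it is locally universal. We prove that it is uncomputable for every II$_1$ factor. The main tool is a lifting theorem for the center of the relative commutant of a tuple with spectral gap, valid in arbitrary tracial ultraproducts.
\end{abstract}
\maketitle

\section{Introduction}

The universal theory of a II$_1$ factor records which patterns of moments can be approximated in it. At one extreme lies the hyperfinite factor $\cR$, which embeds in every II$_1$ factor. At the other lie the locally universal factors of Farah, Hart and Sherman \cite{FHS}, whose ultrapowers contain every separable II$_1$ factor. The Connes Embedding Problem asked whether the two extremes have the same universal theory, and Goldbring and Hart \cite{GH2} observed that a positive answer would make this theory computable. After the proof of $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY}, they showed in \cite{GH3} that the universal theory of $\cR$, and so of every embeddable factor, is not computable. More recently, Arulseelan and Manzoor \cite{AM} used Lin's theorem $\mathrm{MIP}^{\mathrm{co}}=\mathrm{coRE}$ \cite{Lin} to obtain the same conclusion for locally universal factors.

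These results leave open whether some factor between the extremes has a computable universal theory. The two complexity theorems do not combine to answer this. The first gives no upper bound on the value of a game in a non-embeddable factor, and the second gives no lower bound in a factor that is not locally universal. What is needed is one family of sentences whose lower bounds are witnessed by matrices and whose upper bounds hold everywhere. We construct such a family.

\begin{thm*}
Let $I_0,I_1\subseteq\mathbb N$ be disjoint computably enumerable sets. There is a computable sequence $(\sigma_i)$ of $[0,1]$-valued universal sentences such that:
\begin{enumerate}
\item if $i\in I_0$, then $\sigma_i^M=0$ for every tracial von Neumann algebra $M$;
\item if $i\in I_1$, then $\sigma_i^M=1$ for some matrix algebra $M$, and hence for every II$_1$ factor $M$.
\end{enumerate}
In particular, no II$_1$ factor has a computable universal theory.
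\end{thm*}

We make no use of nonlocal games, so this also gives new proofs of the uncomputability theorems of \cite{GH3} and \cite{AM}. It does not recover the efficiency bounds in \cite{JNVWY,Lin}. One might be able to reach our theorem by reopening the compression arguments of those papers, but we know of no place where this is done.

Our proof involves commutants like those in Goldbring and Hart's study \cite{GH1} of McDuff's factors, which builds on work of Boutonnet, Chifan and Ioana \cite{BCI}. If $\vec u$ is a tuple of ``good unitaries'', that is, a tuple with spectral gap, then its relative commutant $C(\vec u)$ is definable. So is the commutant of one such algebra inside another, and statements about these nested commutants can be carried from one factor to another at a fixed cost. We consider $C(\vec u)'\cap C(\vec u)$, the center of $C(\vec u)$. We show that in any tracial ultraproduct this center comes from commutative objects in the coordinates (Theorem \ref{center}). An approximate representation of a suitable group then yields an approximate action on a probability space. There we can run a computation of unbounded length, correcting errors after each step.

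The closest earlier result to Theorem \ref{center} is due to Alekseev, Liu and Thom \cite{ALT}. They prove that in an ultraproduct of \emph{matrix} algebras the whole of $C(\vec u)$ is an ultraproduct of subalgebras. Following Kun \cite{Kun}, their proof selects projections of minimal rank, which is impossible in a diffuse algebra. The principle that spectral gap makes approximate symmetries discrete is due to Kun and Thom \cite{KT}; it also underlies OpenAI's non-sofic group, as recounted in \cite{ALT}. Our error correction is the linearity test of Blum, Luby and Rubinfeld \cite{BLR}, with the Fourier analysis of \cite{BCHKS}.

Section 2 collects what we need from logic, group theory and ultraproducts. Section 3 treats the center of a good commutant and Section 4 treats error correction. The theorem is proved in Section 5. In Section 6 we determine which oracles compute the universal theory of some II$_1$ factor, give an application to embedding problems, and ask a question.

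We use the following conventions. Traces are denoted by $\tau$ and embeddings preserve them. We fix a nonprincipal ultrafilter $\cU$ on $\mathbb N$. Limits in $n$, the symbol $o(1)$ and the phrase ``for most $n$'' all refer to $\cU$. A \emph{sign function} is a function with values in $\{\pm1\}$. If $q$ is a map on functions and $O$ is a set, we write $q(O)$ for $q(1_O)$.

\section{Preliminaries}

\subsection{Logic}

A \emph{universal sentence} has the form $\sup_{\vec x}\varphi(\vec x)$, where $\vec x$ ranges over tuples of contractions. The formula $\varphi$ is built from real parts of traces of $*$-polynomials over $\mathbb Q(\sqrt{-1})$ using $\max$, $\min$ and rational affine operations. The universal theory of $M$ is \emph{computable} if an algorithm approximates $\sigma^M$ to any given accuracy for every universal sentence $\sigma$.

Fix $I_0$ and $I_1$ as in the theorem. The following construction goes back to Post \cite{Post} and Gurevich \cite{Gu}.

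\begin{lemma}\label{ring}
There are a finite alphabet $\mathsf A$, a letter $o\in\mathsf A$, finitely many relations $u=u'$ between nonempty words, and a computable sequence of words $w_i$ with the following properties. Call a word \emph{null} if the relations transform it into a word containing $o$. Let $R$ be the unital $\F$-algebra generated by $\mathsf A$ subject to these relations and $o=0$.
\begin{enumerate}
\item If $i\in I_0$, then $w_i$ is null.
\item If $i\in I_1$, then $w_i$ has nonzero image in a finite quotient of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a deterministic Turing machine that halts in state $o$ on $I_0$ and halts in a different state on $I_1$. Write configurations as words with end markers and instructions as rewriting rules, including rules that add a blank at an end marker. No rule shortens a word, at most one rule applies to a given configuration, and rules applied in either direction take configurations to configurations. These rules are our relations, and $w_i$ is the initial configuration on input $i$. Then (1) is clear.

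Let $i\in I_1$. By determinism, every word equivalent to $w_i$ runs to the same halting configuration as $w_i$. There are therefore finitely many such words, and none contains $o$. Setting to zero every word that is not a subword of one of them gives the required finite quotient.
\end{proof}

\subsection{Some groups with property (T)}

For $d\ge4$, let $G=\EL_d(R)$ be the group generated by the matrices $x_{ab}(r)=I+rE_{ab}$, where $a\ne b$ and $r\in R$. It contains $L=\GL_d(\F)$. Let $G_0$ be the subgroup generated by those with $b\neq1$. It consists of the matrices with first column $e_1$ and lower right block in $\EL_{d-1}(R)$. It contains the stabilizer of $e_1$ in $L$. It also contains $I+rj\ell^T$ whenever $j,\ell\in\F^d$ and $\ell^Tj=\ell^Te_1=0$, since the lower right block of this matrix is conjugate over $\F$ to an elementary matrix.

Put $\Sigma=\{x_{ab}(t):t\in\mathsf A\cup\{1\}\}$ and $\Sigma_0=\Sigma\cap G_0$. These sets generate $G$ and $G_0$. The letter $C$ will denote constants that do not depend on $d$.

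\begin{fact}\label{T}
\
\begin{enumerate}
\item \cite[Theorem 1.1 and \S6]{EJ} For $d\ge3$, the group $\EL_d(R)$ has property (T), with Kazhdan constant at least $1/(C\sqrt d)$ with respect to $\Sigma$.
\item \cite{Ka} The pair $(\EL_2(R)\ltimes R^2,R^2)$ has relative property (T), whether $R^2$ consists of rows or of columns.
\end{enumerate}
\end{fact}

Every element of $G_0$ is a product of an element of $\EL_{d-1}(R)$ and $d-1$ matrices $x_{1b}(r)$, to each of which (2) applies. Hence, for a vector $\xi$ in a unitary representation $\cH$ of $G$,
\begin{equation}\label{kazhdan}
\operatorname{dist}(\xi,\cH^{G})\le Cd\max_{\gamma\in\Sigma}\|\gamma\xi-\xi\|,\qquad
\operatorname{dist}(\xi,\cH^{G_0})\le Cd\max_{\gamma\in\Sigma_0}\|\gamma\xi-\xi\|.
\end{equation}

We also need a group with a large center, of the kind used by de Cornulier \cite{dC} and Thom \cite{Th}. Let $\mathbf G\subseteq\GL_{d+4}(R)$ consist of the matrices
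$$\begin{pmatrix}g&y&c\\0&g'&x\\0&0&1\end{pmatrix},\qquad g\in G,\quad g'\in\EL_3(R),$$
with $x,y,c$ arbitrary. Let $\Gamma$ be the normal subgroup where $g=I$. Let $V\cong R^d$ be the subgroup of $\Gamma$ where moreover $g'=I$ and $x,y$ vanish. Then $V$ is central in $\Gamma$, and $G$ acts on $V$ by matrix multiplication. Put $z=I+E_{1,d+4}\in V$.

The group $\Gamma$ has property (T). Indeed, Fact \ref{T}(2) applies to each elementary matrix in the blocks $x$ and $y$, and each elementary matrix in the block $c$ is a commutator of two of these. Every element of $\Gamma$ is a product of boundedly many such matrices and an element of $\EL_3(R)$.

\subsection{Ultraproducts and spectral gap}

Let $M_n$ be tracial von Neumann algebras. We use their tracial ultraproduct $\m$, their C$^*$-ultraproduct $\fm$, and the Hilbert space ultraproduct $\cH$ of the spaces $L^2(M_n)$. The space $\cH$ is an $\fm$-bimodule with an involution, and it contains $L^2(\m)$. We write $L_x,R_x$ for left and right multiplication by $x\in\fm$.

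A bounded sequence of operators on the spaces $L^2(M_n)$ induces an operator on $\cH$, whose norm is the limit of the norms. If the induced operator is positive and not invertible, then it has a nonzero kernel.

Let $\alpha_{s,n}$ be trace-preserving automorphisms of $M_n$, indexed by a finite set $S$, and put
$$T_n=\frac12+\frac1{4|S|}\sum_s(\alpha_{s,n}+\alpha_{s,n}^{-1}).$$
Let $A\subseteq\m$ be the algebra fixed by all the $\alpha_s$.

\begin{df}
The family $(\alpha_s)$ is \emph{good} if the spectrum of $T$ on $L^2(\m)$ lies in $[0,\lambda]\cup\{1\}$ for some $\lambda<1$.
\end{df}

This holds when the $\alpha_s$ are the images of generators of a property (T) group acting on $\m$. For $\alpha_s=\operatorname{Ad}u_s$ we have $A=C(\vec u)$, and goodness is the spectral gap condition behind the good unitaries of \cite{GH1}.

Any power $\Psi_n=T_n^{t_n}$ is an average $\sum_w\lambda_w\alpha_w$ of automorphisms, and $0\le\Psi_n\le1$ on $L^2(M_n)$. Put
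$$\cE(x)=\ip{(1-\Psi_n)x}{x}=\tfrac12\sum_w\lambda_w\|\alpha_w(x)-x\|_2^2 .$$
It follows from this formula that if $\xi\in\cH$ and $\Psi\xi=\xi$, then
\begin{equation}\label{bimod}
\Psi(x\xi)=\Psi(x)\xi\quad\text{and}\quad\Psi(\xi x)=\xi\Psi(x)\qquad(x\in\fm).
\end{equation}

\begin{lemma}\label{groth}
Suppose that $\Theta=(\Theta_n)$ is an induced operator on $\cH$ that vanishes on $L^2(\m)$. Then there is a projection $e\in\fm$, equal to $0$ in $\m$, such that $\Theta\xi=0$ whenever $e\xi=\xi e=0$.
\end{lemma}

\begin{proof}
The numbers $\epsilon_n=1/n+\sup_{\|x\|\le1}\|\Theta_nx\|_2$ tend to $0$. The noncommutative little Grothendieck inequality \cite[Theorem A.1]{Ha} gives states $\varphi,\psi$ on $M_n$ with
$$\|\Theta_nx\|_2^2\le\epsilon_n^2\big(\varphi(x^*x)+\psi(xx^*)\big).$$
The singular parts of $\varphi$ and $\psi$ vanish on a net of projections $p_i$ increasing to $1$. Applying the inequality to $p_ixp_i$, we see that it holds for the normal parts. Let $f$ be the sum of their densities and put $e_n=1_{(1/\epsilon_n,\infty)}(f)$. Then $\tau(e_n)\le2\epsilon_n$, and $\|\Theta_nx\|_2^2\le2\epsilon_n\|x\|_2^2$ whenever $e_nx=xe_n=0$.
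\end{proof}

The next lemma is a form of Connes' trick \cite[\S I]{Co}.

\begin{lemma}\label{round}
Let $\xi=(x_n)\in\cH$ be nonzero, with $x_n\in M_n$. Suppose that $\Psi\xi=\xi$ and $a\xi=\xi a'=0$, where $a,a'\in\fm$. Then there are partial isometries $v_n\in x_nM_nx_n$, nonzero for most $n$, such that the unit vectors $\sigma=(v_n/\|v_n\|_2)$ and $\sigma'=(v_nv_n^*/\|v_n\|_2)$ are fixed by $\Psi$ and satisfy $a\sigma=\sigma a'=a\sigma'=0$.
\end{lemma}

\begin{proof}
For $x=u|x|$ put $u_t(x)=u1_{(t,\infty)}(|x|^2)$. Then $\int_0^\infty u_t^*u_t\,dt=x^*x$ and $\int_0^\infty u_tu_t^*\,dt=xx^*$. The functions $f_t(s)=\operatorname{sgn}(s)1_{s^2>t}$ satisfy
$$\int_0^\infty|f_t(s)-f_t(s')|^2dt\le2|s-s'|(|s|+|s'|).$$
Integrate this against the joint distribution, under left and right multiplication, of $\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&y\\y^*&0\end{smallmatrix}\right)$. We get
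$$\int_0^\infty\|u_t(x)-u_t(y)\|_2^2\,dt\le2\|x-y\|_2(\|x\|_2+\|y\|_2).$$
Taking $y=\alpha_w(x_n)$ and averaging over $w$, we find that $u_t=u_t(x_n)$ satisfies
$$\int_0^\infty\big(\cE(u_t)+\|a_nu_t\|_2^2+\|u_ta_n'\|_2^2\big)dt=o(1).$$
Since $\int\|u_t\|_2^2\,dt=\|x_n\|_2^2$, we may take $v_n=u_t$ for a suitable $t$. Finally, $\cE(v_nv_n^*)\le4\cE(v_n)$ by the Leibniz rule.
\end{proof}

Our substitute for minimal projections is the following variational lemma.

\begin{lemma}\label{perturb}
Let $N$ be a von Neumann algebra with a faithful normal finite trace. Let $\Phi:N\to N$ be a $*$-preserving linear map that extends to a positive operator on $L^2(N)$. Given $b=b^*\in N$ and $\gamma,\epsilon>0$, there is $0\le h\le1$ in $N$ such that $B=b+\gamma\Phi(h)$ satisfies
$$\gamma\ip{\Phi s}{s}\le24\big(\|Bs\|_2\|s\|_2+\epsilon\tau(s)\big)$$
for every projection $s\in N$.
\end{lemma}

\begin{proof}
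The function $J(h)=\tau(bh)+\frac\gamma2\ip{\Phi h}{h}$ is bounded and continuous on the set $\{0\le h\le1\}$, which is complete for $\|\cdot\|_1$. Ekeland's principle \cite{Ek} gives $h$ with $J(h')\le J(h)+\epsilon\|h'-h\|_1$ for all $h'$ in this set. For $\theta\in\{0,1\}$ take $h'=(1-s)h(1-s)+\theta s$, so that
$$w_\theta:=h'-h=\theta s-sh-(1-s)hs.$$
We have $\|w_\theta\|_1\le3\tau(s)$ and $|\tau(Bw_\theta)|\le3\|Bs\|_2\|s\|_2$. Since $J(h')-J(h)=\tau(Bw_\theta)+\frac\gamma2\ip{\Phi w_\theta}{w_\theta}$, it follows that
$$\gamma\ip{\Phi w_\theta}{w_\theta}\le6\big(\|Bs\|_2\|s\|_2+\epsilon\tau(s)\big).$$
Now use $s=w_1-w_0$ and the positivity of $\Phi$.
\end{proof}

\section{The center of a good commutant}

Throughout this section, $(\alpha_s)$ is good. Our aim is the following theorem.

\begin{thm}\label{center}
Suppose that each $M_n$ has separable predual. There are zero-dimensional compact metrizable spaces $\Omega_n$ and unital positive maps $q_n:C(\Omega_n)\to M_n$ such that the projections of $Z(A)$ are exactly the elements $(q_n(O_n))\in\m$ with $O_n\subseteq\Omega_n$ clopen.
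\end{thm}

\subsection{Passing to a corner}

Goodness says nothing about vectors concentrated on projections of infinitesimal trace. We first find a corner on which the gap holds for those vectors too.

\begin{prop}\label{corner}
Let $e_0\in\fm$ be a projection equal to $0$ in $\m$. There are integers $t_n\ge1$ and a projection $g\in\fm$, with $g=1$ in $\m$ and $ge_0=0$, such that $\Psi=(T_n^{t_n})$ preserves $\cG=g\cH g$ and acts on it as the orthogonal projection onto
$$\cG_0=\{\xi\in\cG:\alpha_s\xi=\xi\text{ for all }s\}.$$
\end{prop}

\begin{proof}
Let $\chi$ be a continuous function that is nonzero exactly on $(\lambda,1)$. Apply Lemma \ref{groth} to $\chi(T)$, and enlarge the resulting projection $e$ so that $e\ge e_0$. Let $e_{j,n}$ be the join of the images of $e_n$ under words of length at most $j$ in the $\alpha_{s,n}^{\pm1}$. Choose $m_n\to\infty$ so slowly that $\tau(e_{m_n,n})\to0$, and put
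$$k_n=1-\frac1{m_n}\sum_{j<m_n}e_{j,n}.$$
Then $0\le k\le1$, $ke=0$, $k=1$ in $\m$, and $\|\alpha_s(k_n)-k_n\|\le1/m_n$.

Thus $K=L_kR_k$ commutes with $T$, and $\chi(T)K=0$. On the closure $\cK$ of $K\cH$, the spectrum of $T$ therefore lies in $[0,\lambda]\cup\{1\}$. Choose $t_n\to\infty$ so slowly that $t_n/m_n\to0$ and $\|(\Psi-T^j)K\|\le\lambda^j$ for every $j$. Then $\Psi$ commutes with $L_k$ and $R_k$. It acts on $\cK$ as the projection onto the space $\cK_0$ of vectors in $\cK$ fixed by all the $\alpha_s$.

Apply Lemma \ref{perturb} in $M_n$ to the map $K_n\Psi_nK_n$, with $b=k_n-\frac12$, $\gamma=1$ and $\epsilon=1/n$. We obtain
$$B=k-\tfrac12+k\Psi(khk)k\in\fm.$$
Put $g_n=1_{(0,\infty)}(B_n)$. In $\m$ we have $B\ge\frac12$, so $g=1$ there. Since $B+\frac12\in k\fm$, we have $g\in k\fm$. Hence $ge_0=0$, $g\cK\subseteq\cK$ and $\cG\subseteq\cK$.

\smallskip
\noindent\textbf{Claim 1:} $L_B$ is bounded below on the vectors fixed by $\Psi$.

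\noindent\textbf{Proof of Claim 1:} Otherwise $1-\Psi+L_B^2$ has a nonzero kernel. By Lemma \ref{round}, the kernel contains a unit vector $\sigma=(s_n/\|s_n\|_2)$ with each $s_n$ a projection. Lemma \ref{perturb} gives $\ip{\Psi K\sigma}{K\sigma}=0$. As $K\sigma$ is fixed by $\Psi$, we get $k\sigma k=0$. The Cauchy--Schwarz inequality gives $\tau(k_n^2s_n)\le\|k_ns_nk_n\|_2\|s_n\|_2$, so $k\sigma=0$. But then $B\sigma=-\sigma/2$, a contradiction.

\smallskip
\noindent\textbf{Claim 2:} $g\cK_0\subseteq\cK_0$.

\noindent\textbf{Proof of Claim 2:} For $\xi\in\cK_0$ we have $k\xi\in\cK_0$. By \eqref{bimod}, $\Psi(khk)k\xi=\Psi(khk^2\xi)\in\cK_0$. Thus $L_B$ preserves $\cK_0$, and by Claim 1 its spectrum there avoids a neighborhood of $0$. Choose continuous functions $f_1\le1_{(0,\infty)}\le f_2$ that agree outside this neighborhood. Then $0\le g-f_1(B)\le(f_2-f_1)(B)$, and the right side annihilates $\cK_0$. So $g$ acts on $\cK_0$ as $f_1(B)$, which proves the claim.

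\smallskip
Therefore $L_g$ commutes with $\Psi$ on $\cK$. Applying the involution, so does $R_g$. The proposition follows.
\end{proof}

\subsection{Cells}

Fix $\Psi$ and $g$ as in Proposition \ref{corner}. Note that $L^2(A)\subseteq\cG_0$ and that $\Psi$ acts on $\m$ as the conditional expectation onto $A$. Put $N_n=g_nM_ng_n$, and let $\Phi_n(x)=g_n\Psi_n(x)g_n$ for $x\in N_n$.

Let $\fa$ be the C$^*$-algebra of those $y\in g\fm g$ for which $L_y$ commutes with $\Psi$ on $\cG$. For such $y$, the operator $R_y$ also commutes with $\Psi$ on $\cG$. If $x\in g\fm g$ and $\xi\in\cG_0$, then $\Phi(x)\xi=\Psi(x\xi)$ by \eqref{bimod}. Consequently
\begin{equation}\label{Phi}
\Phi(x)\in\fa,\qquad\ip{\Phi(x)\xi}{\xi}=\ip{x\xi}{\xi},\qquad\ip{\xi\Phi(x)}{\xi}=\ip{\xi x}{\xi}.
\end{equation}

For a positive contraction $a\in N_n$, apply Lemma \ref{perturb} in $N_n$ to $\Phi_n$, with $b=\Phi_n(a)-\frac9{10}g_n$, $\gamma=\frac1{10}$ and $\epsilon=1/n$. Put $c(a)=1_{(0,\infty)}(B)$. We call the projections $c(a)$ the \emph{cells} of $N_n$.

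\begin{lemma}\label{cell}
Let $a=(a_n)$ be a sequence of positive contractions $a_n\in N_n$, and let $c=(c(a_n))$. Then $c\in\fa$. For a unit vector $\xi\in\cG_0$, if $c\xi=\xi$ then $\ip{a\xi}{\xi}\ge\frac8{10}$, and if $c\xi=0$ then $\ip{a\xi}{\xi}\le\frac9{10}$.
\end{lemma}

\begin{proof}
We have $B\in\fa$ by \eqref{Phi}. Suppose that $L_B$ is not bounded below on $\cG_0$. As in Claim 1 above, there are projections $s_n\in N_n$ such that $\sigma=(s_n/\|s_n\|_2)\in\cG_0$ and $B\sigma=0$. Since $\ip{\Phi\sigma}{\sigma}=1$, this contradicts Lemma \ref{perturb}. The argument of Claim 2 now gives $c\in\fa$. The inequalities follow from \eqref{Phi} and $b\le B\le b+\frac1{10}g$.
\end{proof}

\begin{df}
Let $c,c'$ be cells of $N_n$. Write $c\perp c'$ if the operator $x\mapsto c\Phi_n(x)c'$ on $L^2(N_n)$ has norm less than $\frac12$. Write $c\preceq c'$ if every cell $r$ with $r\perp c'$ satisfies $r\perp c$. Call $c$ \emph{nontrivial} if $c\not\perp c$.
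\end{df}

The relation $\perp$ is symmetric and $\preceq$ is transitive. For sequences of cells $c$ and $c'$, the operator $L_cR_{c'}\Psi$ is a projection on $\cG$, so its norm is $0$ or $1$. Hence
\begin{equation}\label{perp}
c_n\perp c'_n\text{ for most }n\quad\Longleftrightarrow\quad c\,\cG_0c'=0.
\end{equation}
If $c\,\cG_0\ne0$, then $c_n$ is nontrivial for most $n$, because the vector $\sigma'$ supplied by Lemma \ref{round} is self-adjoint.

\begin{lemma}\label{meet}
For most $n$, any two cells of $N_n$ with $c\not\perp c'$ have a nontrivial common lower bound for $\preceq$.
\end{lemma}

\begin{proof}
Suppose that $c=(c_n)$ and $c'=(c'_n)$ are sequences of counterexamples. By \eqref{perp} and Lemma \ref{round}, there are partial isometries $v_n\in N_n$ whose associated vectors $\sigma,\sigma'\in\cG_0$ satisfy $\sigma=c\sigma c'$ and $\sigma'=c\sigma'$. The contraction $x=c\Phi(v)c'\in\fa$ satisfies
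$$x\sigma^*=c\Psi(v\sigma^*)=\sigma'.$$
So $a=xx^*$ has norm $1$ on $\cG_0$. Let $r=(c(a_n))$. By Lemma \ref{cell} we have $r\cG_0\ne0$, so $r_n$ is nontrivial for most $n$.

Let $r'$ be any sequence of cells for which there is a nonzero $\zeta\in r'\cG_0r$. Then $\|\zeta x\|^2=\ip{a\zeta^*}{\zeta^*}\ge\frac8{10}\|\zeta\|^2$. Thus $\zeta x\in r'\cG_0c'$ and $\zeta c\in r'\cG_0c$ are both nonzero. Since $r'$ was arbitrary, \eqref{perp} shows that $r_n\preceq c_n$ and $r_n\preceq c_n'$ for most $n$, a contradiction.
\end{proof}

Let $\cF$ be a finite set of cells of $N_n$. As in forcing, we say that a nontrivial cell $r$ \emph{decides} $\cF$ if, for each $c\in\cF$, either $r\preceq c$ or $r\perp c$. These alternatives are exclusive. Repeated use of Lemma \ref{meet} shows that, for most $n$, every nontrivial cell lies above one that decides $\cF$. Because $\preceq$ is exactly transitive, no error accumulates in this process, however large $\cF$ is.

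An \emph{$(\cF,\theta)$-partition} is a finite family $x_i\in N_n$, together with cells $r_i$ deciding $\cF$, such that
$$x_i=r_ix_i,\qquad\sum x_i^*x_i\le1,\qquad\tau\Big(1-\sum x_i^*x_i\Big)\le\theta,\qquad\sum\cE(x_i)\le\theta.$$

\begin{lemma}\label{partition}
There are $\theta_n\to0$ such that, for most $n$, every finite $\cF$ admits an $(\cF,\theta_n)$-partition.
\end{lemma}

\begin{proof}
Fix $\theta\in(0,1)$ and finite sets $\cF_n$. It is enough to find $(\cF_n,6\theta)$-partitions for most $n$. Consider the convex cone generated by the elements $x^*x$, where $x\in N_n$, $\cE(x)\le\theta\|x\|_2^2$, and $x=rx$ for some $r$ deciding $\cF_n$.

We claim that, for most $n$, the $L^1$-distance from $1$ to this cone is less than $\theta$. If not, the Hahn--Banach theorem gives self-adjoint contractions $f_n$ with $\tau(f_n)\ge\theta$ and $\tau(f_nx^*x)\le0$ for all such $x$. Put $y=\Phi(gfg)\in\fa$. Since $1\in\cG_0$, the spectrum of $L_y$ on $\cG_0$ meets $[\theta,1]$. Let $a=\psi(y)$, where $\psi:\mathbb R\to[0,1]$ is continuous, vanishes below $\theta/2$, and equals $1$ above $\theta$. Then $a$ has norm $1$ on $\cG_0$, so the cells $c_n=c(a_n)$ are nontrivial for most $n$.

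Choose $r_n\preceq c_n$ deciding $\cF_n$. Then $r_n\not\perp c_n$, so there is a nonzero $\xi\in r\cG_0c$. By Lemma \ref{cell}, the vector $\zeta=\xi a^{1/2}\in r\cG_0$ is nonzero, and
$$\ip{\zeta f}{\zeta}=\ip{\zeta y}{\zeta}\ge\tfrac\theta2\|\zeta\|^2.$$
Representatives $x_n=r_nx_n\in N_n$ of $\zeta$ now contradict the choice of $f_n$. This proves the claim.

So there is $H=\sum x_i^*x_i$ in the cone with $\|H-1\|_1<\theta$, and $\sum\cE(x_i)\le2\theta$. Put $\tilde x_i=x_i\max(H,1)^{-1/2}$. Then $\sum\tilde x_i^*\tilde x_i=\min(H,1)$ and
$$\sum\|\tilde x_i-x_i\|_2^2=\tau\big((H^{1/2}-1)_+^2\big)\le\theta.$$
Thus $\sum\cE(\tilde x_i)\le6\theta$, and $(\tilde x_i)$ is the required partition.
\end{proof}

\subsection{Proof of Theorem \ref{center}}

We begin with an estimate. Suppose that $x_i=r_ix_i$ and $x_j'=r_j'x_j'$ lie in $N_n$, where $r_i\perp r_j'$ for all $i,j$. Suppose also that $h=\sum x_i^*x_i$ and $h'=\sum x_j'^*x_j'$ are at most $1$, and let $y\in M_n$ be a contraction. Each $\xi_{ij}=x_iyx_j'^*$ equals $r_i\xi_{ij}r_j'$, so $\|\xi_{ij}\|_2^2\le2\cE(\xi_{ij})$. Summing, and using the Leibniz rule together with $h,h'\le1$, we obtain
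\begin{equation}\label{orth}
\tau(hyh'y^*)\le6\Big(\sum\cE(x_i)+\cE(y)+\sum\cE(x_j')\Big).
\end{equation}
The Leibniz rule also gives $\cE(h)\le4\sum\cE(x_i)$.

Let $\Omega_n$ be the space of all functions from the cells of $N_n$ to $\{0,1\}$. For each finite $\cF$, choose an $(\cF,\theta_n)$-partition. Define $\omega_i\in\Omega_n$ by setting $\omega_i(c)=1$ exactly when $r_i\preceq c$, and put $q_\cF(f)=\sum f(\omega_i)x_i^*x_i$. Let $q_n$ be a pointwise ultraweak cluster point of the net $(q_\cF)$. Then $q_n(1)\le1$ and $\tau(1-q_n(1))\le\theta_n$.

Let $O$ be a clopen set that depends only on coordinates in $\cF\cap\cF'$. If $\omega_i\in O$ comes from the first partition and $\omega_j'\notin O$ from the second, then $r_i$ and $r'_j$ decide some cell in opposite ways, so $r_i\perp r_j'$. Apply \eqref{orth} and take the two limits in turn. As $\cE$ is weakly lower semicontinuous, we get
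$$\tau\big(q_n(O)\,y\,q_n(O^c)\,y^*\big)\le12\theta_n+6\cE(y),\qquad\cE(q_n(O))\le4\theta_n.$$
So any $p=(q_n(O_n))$ lies in $A$ and satisfies $py(1-p)=0$ for all $y\in A$. That is, $p$ is a projection in $Z(A)$.

Conversely, let $p\in Z(A)$ be a projection, and lift it to projections $p_n$. The operator $L_pR_{1-p}\Psi$ vanishes on $L^2(\m)$; let $e$ be the projection that Lemma \ref{groth} provides for it. Put
$$a_n=p_n\wedge g_n\wedge(1-e_n),\qquad a_n'=(1-p_n)\wedge g_n\wedge(1-e_n),$$
and let $c_n=c(a_n)$ and $c_n'=c(a_n')$. In $\m$ we have $a=p$ and $c\in A$. Applying Lemma \ref{cell} to the vectors $c(1-p)$ and $(1-c)p$ shows that both are zero. So $c=p$ in $\m$, and likewise $c'=1-p$.

We check that $c_n\perp c_n'$ for most $n$. Otherwise there is a unit vector $\xi\in c\,\cG_0c'$. By Lemma \ref{cell}, the vector $\xi'=a\xi a'$ satisfies $\|\xi-\xi'\|^2\le\frac4{10}$, so it is nonzero. Since $e\xi'=\xi'e=0$ and $p\xi'(1-p)=\xi'$, we have
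$$0=\ip{\Psi\xi'}{\xi'}\ge|\ip{\xi'}{\xi}|^2=\|\xi'\|^4,$$
which is absurd.

Let $O_n=\{\omega:\omega(c_n)=1\}$, and suppose that $c_n\in\cF$. If $\omega_i\notin O_n$, then $r_i\perp c_n$. If $\omega_i\in O_n$, then $r_i\perp c_n'$. Apply \eqref{orth} with $y=1$ and with the one-element family $c_n$, respectively $c_n'$. We find that $\tau(q_n(O_n^c)c_n)$ and $\tau(q_n(O_n)c_n')$ tend to $0$. Hence $(q_n(O_n))=p$.

Finally, we make $q_n$ unital by adding $1-q_n(1)$ times a point evaluation. By separability, we may keep only countably many coordinates of $\Omega_n$ without changing the $\|\cdot\|_2$-closure of the set of all $q_n(O)$. \qed

\section{Error correction}

\subsection{Exact actions}

Let $G$ act on a probability space, preserving the measure. All functions in this subsection take values in $[-1,1]$. Let $F$ be the free group on $\Sigma$. For each nonzero $i\in\F^d$, fix $l_i\in F$ representing an element of $L$ that sends $e_1$ to $i$, with $l_{e_1}=1$. Put $f_i=l_if$ and $f_0=1$, and define
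$$\rho(f)=\avg_{i,j\in\F^d}(1-f_if_jf_{i+j}),\qquad D(f)=\rho(f)+\sum_{\gamma\in\Sigma_0}|\gamma f-f|.$$

Suppose that $f$ is $G_0$-invariant. The description of $G_0$ shows that $lf_i=f_{li}$ for $l\in L$, and that
\begin{equation}\label{fixes}
I+rj\ell^T\text{ fixes }f_i\quad\text{whenever }\ell^Tj=\ell^Ti=0.
\end{equation}
In particular, $x_{ab}(r)$ fixes $f_i$ when $i_b=0$.

We call $f$ a \emph{solution} if $D(f)=0$. Equivalently, $f$ is a $G_0$-invariant sign function with $f_if_j=f_{i+j}$ for all $i,j$. The solutions form a group under multiplication. For $r\in R$, put
$$r*f=f_{e_2}\cdot x_{12}(r)f_{e_2}.$$

\begin{lemma}\label{module}
If $f$ is a solution, then so is $r*f$. Moreover, $s*(r*f)=(sr)*f$ and $0*f=1$.
\end{lemma}

\begin{proof}
Write the group of sign functions additively, and abbreviate $f_{e_b}$ to $f_b$. For distinct $a,b,c$, the element $x_{ab}(r)x_{ac}(r)$ fixes $f_b+f_c$ by \eqref{fixes}. It follows that $F_a(r):=x_{ab}(r)f_b+f_b$ does not depend on $b\neq a$.

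If $c'\neq a$, choose $b\notin\{a,c,c'\}$. Then $x_{cc'}(s)$ commutes with $x_{ab}(r)$ and fixes $f_b$, so it fixes $F_a(r)$. Next, the identity $x_{ca}(s)x_{ab}(r)=x_{ab}(r)x_{cb}(sr)x_{ca}(s)$ gives
$$x_{ca}(s)F_a(r)=F_a(r)+F_c(sr).$$
So $r*f=F_1(r)$ is $G_0$-invariant. Taking $s=1$, we see that the additive map $i\mapsto\sum_ai_aF_a(r)$ is $L$-equivariant, so it equals $i\mapsto(r*f)_i$. Thus $r*f$ is a solution, and $s*(r*f)=x_{12}(s)F_2(r)+F_2(r)=F_1(sr)$. The last assertion is clear.
\end{proof}

\begin{lemma}\label{conc}
Suppose that the action is ergodic. Let $h_{ij}$, for $i,j\in\F^d$, be $[0,2]$-valued functions such that $lh_{ij}=h_{li,lj}$ for $l\in L$, and $x_{ab}(r)$ fixes $h_{ij}$ when $i_b=j_b=0$. Then $h=\avg h_{ij}$ has variance at most $Cd^22^{-d}\int h$.
\end{lemma}

\begin{proof}
For $\ell\ne0$, let $h^\ell$ be the average of $h_{ij}$ over $i,j\in\ell^\perp$. In terms of Fourier coefficients on $\F^d\times\F^d$,
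$$h^\ell-h=\hat h(\ell,0)+\hat h(0,\ell)+\hat h(\ell,\ell).$$
By Parseval's identity, $\sum_{\ell\neq0}(h^\ell-h)^2\le6h$ pointwise. The group $L$ permutes the $h^\ell$ transitively and fixes $h$, so $\|h^\ell-h\|_2^2\le6(2^d-1)^{-1}\int h$. Each $\gamma\in\Sigma$ fixes some $h^\ell$. Now apply \eqref{kazhdan}.
\end{proof}

A \emph{local rule} is a map $f\mapsto\vartheta(\gamma_1f,\dots,\gamma_kf)$, where $\gamma_j\in F$ and $\vartheta:[-1,1]^k\to[-1,1]$ is built from polynomials over $\mathbb Q$ using $\max$, $\min$ and composition. Put $\eta=1/200$.

\begin{prop}\label{correct}
If $d$ is large enough, there are $\delta>0$ and a local rule $\mathbf C$, fixing every solution in every action, such that the following hold in every ergodic action. Distances are taken in $L^1$.
\begin{enumerate}
\item Distinct solutions are at distance at least $\frac12$.
\item If $\int D(f)\le\delta$, then $f$ is within $\eta$ of a solution.
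\item If $f$ is within $2\eta$ of a solution $f^*$, then $\mathbf Cf$ is within $\eta$ of $f^*$ and $\int D(\mathbf Cf)\le\delta/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f\neq1$ be a solution, and apply Lemma \ref{conc} to $h_{ij}=1-f_i$. The function $h$ is $\{0,1\}$-valued, and its mean $m$ satisfies $0<m\le\|1-f\|_1$. As $m(1-m)\le Cd^22^{-d}m$, we get $m\ge\frac12$ for large $d$. This proves (1).

For a character $\chi$ of $\F^d$, put $\hat f(\chi)=\avg_if_i\chi(i)$. Let $\psi$ be $0$ below $\frac34$, $1$ above $\frac78$, and affine in between. Define
$$\tilde f=\sum_\chi\psi(\hat f(\chi))\chi(e_1).$$
At each point at most one term is nonzero, by Parseval's identity, so this is a local rule. Let $E$ be the conditional expectation onto the $G_0$-invariant functions.

\smallskip
\noindent\textbf{Claim:} If $d$ is large, $f$ is $G_0$-invariant and $\epsilon:=\int\rho(f)\le\frac1{20}$, then $\int\rho(E\tilde f)\le\epsilon/2$ and $\|E\tilde f-f\|_1\le3\epsilon$.

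\noindent\textbf{Proof of Claim:} By Lemma \ref{conc}, the $L$-invariant set $W=\{\rho(f)>\frac1{10}\}$ has measure $\beta\le Cd^22^{-d}\epsilon$. We have
$$\rho(f)=1-\sum_\chi\hat f(\chi)^3\ge1-\max_\chi\hat f(\chi).$$
So at each $x\notin W$ there is a character $\chi_x$ with $\avg_i|f_i(x)-\chi_x(i)|\le\rho(f)(x)$, and $\tilde f_i(x)=\chi_x(i)$ for all $i$. Averaging over $i\neq0$ gives $\|\tilde f-f\|_1\le2\epsilon+2\beta$. Also $\int\rho(\tilde f)\le2\beta$.

Let $\gamma=x_{ab}(t)\in\Sigma_0$, and suppose that $x,\gamma x\notin W$. On the hyperplane $\{i:i_b=0\}$ we have $f_i(\gamma x)=f_i(x)$. The mean of $|\chi_x-\chi_{\gamma x}|$ over this hyperplane is therefore at most $\frac25$, so the two characters agree there. The hyperplane contains $e_1$, and so $\tilde f(\gamma x)=\tilde f(x)$. Thus $\|\gamma\tilde f-\tilde f\|_2^2\le8\beta$, and \eqref{kazhdan} gives $\|\tilde f-E\tilde f\|_2^2\le Cd^2\beta$.

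Off $W$ we have $|\tilde f-E\tilde f|=\tilde f(\tilde f-E\tilde f)$. Hence
$$\|\tilde f-E\tilde f\|_1\le\|\tilde f-E\tilde f\|_2^2+4\beta\le Cd^42^{-d}\epsilon.$$
Since $\rho$ is $3$-Lipschitz in $L^1$, the claim follows.

\smallskip
By the claim, the iterates of $f\mapsto E\tilde f$ converge to a solution, and the $k$th iterate is within $6\cdot2^{-k}\epsilon$ of the limit. If $\int D(f)$ is small, then $\|f-Ef\|_1$ and $\int\rho(Ef)$ are small by \eqref{kazhdan}. This gives (2).

If $f$ is within $2\eta$ of $f^*$, then $\int\rho(Ef)\le6\eta$. The iterates starting at $Ef$ converge to a solution within $38\eta$ of $f^*$, which equals $f^*$ by (1). The map $f\mapsto\tilde f$ is Lipschitz in $L^2$. By \eqref{kazhdan}, powers of the lazy average over $\Sigma_0^{\pm1}$ converge to $E$ in norm, uniformly over all actions. To define $\mathbf C$, take sufficiently many iterations and replace each $E$ by a sufficiently high such power. Every step fixes solutions, and (3) holds.
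\end{proof}

From now on $d$, $\delta$ and $\mathbf C$ are fixed. For $t\in\mathsf A$, define the local rule $\theta_t(f)=\mathbf C(t*f)$. For a word $w=t_1\cdots t_k$, let $\theta_w=\theta_{t_1}\circ\dots\circ\theta_{t_k}$. If $f$ is a solution, then $\theta_w(f)=w*f$.

\subsection{Approximate actions}

Let $F$ act by shifts on $X=\{\pm1\}^F$, and let $v\in C(X)$ be the coordinate at the identity. Let $v'$ and $v''$ be the two copies of $v$ on $X^2$. Local rules make sense for functions on $X$ and $X^2$. The point of the next proposition is that its conclusion is uniform in $w$.

\begin{prop}\label{robust}
Let $\mu_n$ be probability measures on $X^2$ such that:
\begin{itemize}
\item $\|\gamma\mu_n-\mu_n\|\to0$ in total variation for each $\gamma\in\Sigma$;
\item $\mu_n(\Fix(r))\to1$ for each $r\in\ker(F\to G)$;
\item $\int\Delta\,d\mu_n\to0$, where $\Delta=D(v')+D(v'')+|v'-v''|$.
\end{itemize}
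Then, for most $n$, we have $\int|\theta_w(v')-\theta_w(v'')|\,d\mu_n\le\frac1{10}$ for all words $w$, and $\int|\theta_w(v')-1|\,d\mu_n\le\frac1{10}$ for all null words $w$.
\end{prop}

\begin{proof}
We first pass to measure-preserving transformations. Let $\nu_n$ be a convex combination of all translates of $\mu_n$, with positive weights. The Maharam extension
$$\gamma(x,t)=\Big(\gamma x,\ t\,\tfrac{d\gamma\nu_n}{d\nu_n}(\gamma x)\Big)$$
is an action of $F$ on $X^2\times(0,\infty)$ that preserves $\nu_n\times\mathrm{Leb}$. The region $Y_n$ under the graph of $d\mu_n/d\nu_n$ has measure $1$, and its projection $\pi_n$ to $X^2$ carries this measure to $\mu_n$. The set $Y_n\triangle\gamma Y_n$ has measure $o(1)$, and $r$ acts trivially almost everywhere above $\Fix(r)$. Modifying each generator on a set of measure $o(1)$, we obtain automorphisms $\alpha_{\gamma,n}$ of $Y_n$. They induce an action of $G$ on the tracial ultraproduct of the algebras $M_n=L^\infty(Y_n)$, so they form a good family.

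Let $W_n\subseteq Y_n$ consist of the points $y$ where one of the following happens: $\pi_n$ fails to be equivariant at $y$ for a generator or its inverse; $\Delta(\pi_ny)\ne0$; or $\pi_ny$ is moved by one of the first $k_n$ elements of $\ker(F\to G)$. The function $\Delta$ takes finitely many values, so $W_n$ has measure $o(1)$ if $k_n\to\infty$ slowly enough. Apply Proposition \ref{corner} with $e_0=(1_{W_n})$. Viewing $f\in C(X^2)$ as a function on $Y_n$, define a seminorm
$$\|f\|_{(n)}=\sup\big\{\ip{|f|\xi}{\xi}:\xi=\Psi_n(g_n\zeta),\ \|\zeta\|_2\le1\big\}.$$
For a bounded sequence $f=(f_n)$, the limit $\|f\|_\cU=\lim\|f_n\|_{(n)}$ is the supremum of $\ip{|f|\xi}{\xi}$ over unit vectors $\xi\in\cG_0$. In particular, $\|\Delta\|_\cU=0$ and $\lim\int|f_n|\,d\mu_n\le\|f\|_\cU$.

\smallskip
\noindent\textbf{Claim:} Let $f^0,\dots,f^k$ be bounded sequences in $C(X^2)$, and let $\epsilon>0$. There are an ergodic action of $G$ and a unital $F$-equivariant $*$-homomorphism $f\mapsto\bar f$, from the algebra generated by the translates of the $f^j$ into $L^\infty$ of that action, such that $\|\bar f^j\|_1\le\|f^j\|_\cU$ for all $j$ and $\|\bar f^0\|_1\ge\|f^0\|_\cU-\epsilon$.

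\noindent\textbf{Proof of Claim:} Choose a unit vector $\xi\in\cG_0$ with $\ip{|f^0|\xi}{\xi}>\|f^0\|_\cU-\epsilon$. It defines a measure $m$ on the spectrum of the separable C$^*$-algebra generated by the translates. Since $e_0\xi=0$, we have $\alpha_\gamma(f\xi)=(\gamma f)\xi$, and $(rf-f)\xi=0$ for $r\in\ker(F\to G)$. Thus $m$ is invariant, the action factors through $G$ modulo null sets, and $f\mapsto f\xi$ extends to an equivariant isometry $L^2(m)\to\cG$. If $U$ is an invariant set, then the image of $1_U$ lies in $\cG_0$, so
$$\int_U|f^j|\,dm\le\|f^j\|_\cU\,m(U).$$
Hence almost every ergodic component of $m$ satisfies the upper bounds. A set of components of positive measure satisfies the lower bound, which proves the claim.

\smallskip
Let $\cV_n$ be the set of continuous $f:X^2\to[-1,1]$ with $\|D(f)\|_{(n)}\le\delta$. It contains $1$, and it contains $v'$ and $v''$ for most $n$. We assert that, for most $n$, the following hold for all $f,f'\in\cV_n$ and $t\in\mathsf A$.
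\begin{enumerate}
\item[(a)] $\theta_tf\in\cV_n$.
\item[(b)] If $\|f-f'\|_{(n)}\le\frac14$, then $\|f-f'\|_{(n)}\le3\eta$ and $\|\theta_tf-\theta_tf'\|_{(n)}\le3\eta$.
\item[(c)] $\|\theta_uf-\theta_{u'}f\|_{(n)}\le3\eta$ for each defining relation $u=u'$, and $\|\theta_of-1\|_{(n)}\le3\eta$.
\end{enumerate}
To see this, consider an ergodic action and a function with $\int D(f)\le\delta$. By Proposition \ref{correct} and Lemma \ref{module}, $f$ is within $\eta$ of a unique solution $f^*$. Moreover, $\theta_tf$ is within $\eta$ of $t*f^*$ and $\int D(\theta_tf)\le\delta/2$. So the $L^1$ versions of (a), (b) and (c) hold in ergodic actions, with $\delta/2$ and $2\eta$ in place of $\delta$ and $3\eta$ in the conclusions. Homomorphisms as in the claim commute with local rules, so a sequence of counterexamples to the assertion would contradict the claim.

Fix such an $n$, and write $f\sim f'$ if $\|f-f'\|_{(n)}\le\frac14$. By (b), this is an equivalence relation on $\cV_n$. By (a) and (b), the $\theta_t$ act on its classes. By (c), this action satisfies the defining relations exactly, and $\theta_o$ sends every class to the class of $1$, which each $\theta_t$ fixes. For most $n$ we also have $v'\sim v''$. Hence $\theta_w(v')\sim\theta_w(v'')$ for all $w$, and $\theta_w(v')\sim1$ for all null $w$. To finish, use (b) and the fact that $\int|f|\,d\mu_n\le\|f\|_{(n)}+o(1)$ uniformly for $\|f\|_\infty\le2$.
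\end{proof}

\section{The main result}

Fix a finite generating set $S$ of $\mathbf G$ that contains $\Sigma$, $z$ and a generating set of $\Gamma$. Enumerate as $r_1,r_2,\dots$ the words in $S^{\pm1}$, reduced or not, that are trivial in $\mathbf G$. We evaluate words on a tuple of contractions $a=(a_s)_{s\in S}$ by reading $s^{-1}$ as $a_s^*$. Call $a$ \emph{$m$-approximate} if $\re\tau(r_j(a))\ge1-1/m$ for all $j\le m$.

If $a_n$ is an $n$-approximate tuple in $M_n$, then it is within $o(1)$ of a tuple of unitaries $u_n$, and these define a representation $\pi:\mathbf G\to U(\m)$.

\begin{df}
An \emph{$\epsilon$-certificate} for a tuple $a$ in $M$ is a unital positive map $q:C(X)\to M$ such that $\re\tau(q(v)a_z)\ge1-\epsilon$ and
$$\tau\big(q(\gamma f)\,a_\gamma\,q(f)\,a_\gamma^*\big)\ge1-\epsilon$$
for all $\gamma\in\Sigma$ and all continuous sign functions $f$. Its \emph{value} at a word $w$ is $\tau(q(\theta_w(v)))$.
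\end{df}

\begin{prop}\label{exist}
For each $\epsilon>0$ there is $m$ such that every $m$-approximate tuple has an $\epsilon$-certificate.
\end{prop}

\begin{proof}
Suppose that $a_n$ is an $n$-approximate tuple without an $\epsilon$-certificate. We may assume that it generates $M_n$. Since $\Gamma$ has property (T), Theorem \ref{center} applies to $A=\pi(\Gamma)'\cap\m$. As $z$ is central in $\Gamma$, we have $\pi(z)\in Z(A)$. So $\pi(z)=(q_n(f_n^0))$ for some sign functions $f_n^0$.

Fix $\gamma\in\Sigma$, and define a probability measure $m_n$ on $\Omega_n^2$ by
$$\int f(\omega)f'(\omega')\,dm_n=\tau\big(q_n(f)\,u_{\gamma,n}\,q_n(f')\,u_{\gamma,n}^*\big).$$
As $\Gamma$ is normal, $\pi(\gamma)$ normalizes $Z(A)$. So there are $\epsilon_n\to0$ such that, for each continuous sign function $f'$, some sign function $f$ makes this integral at least $1-\epsilon_n$. The conditional expectation of $f'(\omega')$ given $\omega$ then has $2$-norm at least $1-\epsilon_n$.

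Average over random signs on the pieces of finer and finer clopen partitions. We find that two copies of $\omega'$ that are conditionally independent given $\omega$ coincide with probability $1-o(1)$. Equivalently, the conditional mass of the point $\omega'$ given $\omega$ has mean $1-o(1)$. The same holds with $\omega$ and $\omega'$ interchanged. The pairs for which both conditional masses exceed $\frac12$ thus form a set of measure $1-o(1)$. This set is the graph of a Borel partial bijection $\omega'\mapsto\omega$.

Identify $\Omega_n$ with $\Omega_n\times\{0\}$, and extend these partial bijections to Borel bijections of $\Omega_n\times\mathbb Z$. This gives a Borel action of $F$. Regard $q_n$ as an operator-valued measure carried by $\Omega_n\times\{0\}$. Then, uniformly over Borel sign functions $f$,
$$\tau\big(q_n(\gamma f)\,u_{\gamma,n}\,q_n(f)\,u_{\gamma,n}^*\big)=\int f(\gamma^{-1}\omega)f(\omega')\,dm_n\ge1-o(1).$$
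Extend $f_n^0$ by $1$, and push $q_n$ forward along the equivariant map $\Omega_n\times\mathbb Z\to X$ that pulls $v$ back to $f_n^0$. The result is an $o(1)$-certificate for $a_n$, a contradiction.
\end{proof}

\begin{prop}\label{sound}
There are $\epsilon>0$ and $m$ with the following property. If $a$ is an $m$-approximate tuple in $M$, then the values of any two $\epsilon$-certificates for $a$ in $M$ differ by at most $\frac1{10}$ at every word. At null words, these values are at least $\frac9{10}$.
\end{prop}

\begin{proof}
Suppose that $a_n$, $q_n$ and $q_n'$ form a counterexample for $\epsilon=1/n$ and $m=n$. Define $\mu_n$ on $X^2$ by $\mu_n(O\times O')=\tau(q_n(O)q_n'(O'))$. Its marginals are $\tau\circ q_n$ and $\tau\circ q_n'$. It suffices to verify the three hypotheses of Proposition \ref{robust}.

Fix $\gamma\in\Sigma$ and finite clopen partitions $(O_i)$ and $(O_j')$ of $X$. Put
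$$b_i=q_n(O_i)^{1/2},\qquad\tilde b_i=u_{\gamma,n}^*\,q_n(\gamma O_i)^{1/2}\,u_{\gamma,n},$$
and define $b_j',\tilde b_j'$ in the same way from $q_n'$. Averaging the certificate inequality over $f=\sum\pm1_{O_i}$ gives $\sum\tau(\tilde b_i^2b_i^2)\ge1-o(1)$. Since $\tau(\tilde b_ib_i)\ge\tau(\tilde b_i^2b_i^2)$, we get $\sum\|b_i-\tilde b_i\|_2^2=o(1)$, and similarly for the primed elements. So the unit vectors $(b_ib_j')$ and $(\tilde b_i\tilde b_j')$ in $\bigoplus_{i,j}L^2(M_n)$ are at distance $o(1)$, uniformly in the partitions. The squared norms of their entries are $\mu_n(O_i\times O_j')$ and $\mu_n(\gamma O_i\times\gamma O_j')$. This gives the first hypothesis.

For any continuous sign functions $f_n$, the certificate inequality shows that $(q_n(f_n))$ is unitary in $\m$ and that
$$(q_n(\gamma f_n))=\pi(\gamma)(q_n(f_n))\pi(\gamma)^*\qquad(\gamma\in F).$$
By the multiplicative domain theorem, the $q_n$ therefore induce a $*$-homomorphism on the C$^*$-algebra generated by such sequences. If $r\in\ker(F\to G)$, it follows that $\int f_n\cdot rf_n\,d(\tau\circ q_n)\to1$ for every such sequence. Taking random signs on fine partitions, we see that $\Fix(r)\subseteq X$ has measure $1-o(1)$ for $\tau\circ q_n$. The same holds for $q_n'$, which gives the second hypothesis.

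Finally, both homomorphisms send $\gamma v$ to $\pi(\gamma z\gamma^{-1})$. The element $z$ is fixed by $G_0$, and its conjugates under $L$ satisfy $z_iz_j=z_{i+j}$. So both homomorphisms annihilate $D(v)$. Since also $\tau(q_n(v)q_n'(v))\to1$, the third hypothesis holds.
\end{proof}

\begin{proof}[Proof of the Theorem]
Fix a rational $\epsilon>0$ and an $m$ for which Propositions \ref{exist} and \ref{sound} both hold. These constants and the words $r_1,\dots,r_m$ do not depend on $i$. By the \emph{law} of a tuple we mean the list of its $*$-moments. Consider the laws of $m$-approximate tuples that have, in some ambient tracial algebra, an $\epsilon$-certificate whose value at $w_i$ is at least $\frac23$. Call this set $P_i$. Define $Q_i$ in the same way, with value at most $\frac13$.

\smallskip
\noindent\textbf{Claim 1:} $P_i\cap Q_i=\emptyset$. If $i\in I_0$, then $P_i$ contains the law of every $m$-approximate tuple.

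\noindent\textbf{Proof of Claim 1:} Two certificates for the same law can be placed in one algebra by taking an amalgamated free product. Both statements then follow from Propositions \ref{exist} and \ref{sound}.

\smallskip
\noindent\textbf{Claim 2:} If $i\in I_1$, then some exact representation of $\mathbf G$ in a matrix algebra has its law in $Q_i$.

\noindent\textbf{Proof of Claim 2:} Let $\bar R$ be a finite quotient of $R$ in which $w_i\neq0$. Let $\pi$ be the regular representation of the image of $\mathbf G$ in $\GL_{d+4}(\bar R)$. The group $G$ acts by conjugation on the abelian algebra generated by $\pi(V)$. For this action $\pi(z)$ is a solution, and $r*\pi(z)=\pi(I+rE_{1,d+4})$. The equivariant $*$-homomorphism $C(X)\to\pi(V)''$ sending $v$ to $\pi(z)$ is a $0$-certificate. Its value at $w_i$ is $\tau(\pi(I+w_iE_{1,d+4}))=0$.

\smallskip
\noindent\textbf{Claim 3:} From $i$ one can compute a $*$-polynomial $p_i$ over $\mathbb Q(\sqrt{-1})$ with $\re\tau(p_i)<0$ on $P_i$ and $\re\tau(p_i)>1$ on $Q_i$.

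\noindent\textbf{Proof of Claim 3:} A certificate is given by the countably many positive contractions $q(O)$, for $O$ clopen. Consider the joint moments of these and of $a$, as a point in a countable product of unit discs. Being the law of a family of contractions in a tracial von Neumann algebra is expressed by a computable list of non-strict rational linear inequalities. So is every other condition in the definitions of $P_i$ and $Q_i$, since $\theta_{w_i}(v)$ is a rational step function computable from $i$.

Thus $P_i$ and $Q_i$ are projections of compact convex sets, so they are compact and convex. They are disjoint, so a suitable $p_i$ exists by the Hahn--Banach theorem. By compactness, each of the two desired inequalities already follows from finitely many inequalities on the corresponding list. Whether such a finite implication holds is decidable in the real field. We can therefore find $p_i$ by searching.

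\smallskip
Now put
$$\sigma_i=\sup_a\ \max\Big(0,\ \min\Big(1,\ \re\tau(p_i(a)),\ \min_{j\le m}\big[1-m\big(1-\re\tau(r_j(a))\big)\big]\Big)\Big).$$
Let $i\in I_0$. If $a$ is $m$-approximate, then $\re\tau(p_i(a))<0$ by Claim 1. If it is not, then the last entry of the minimum is negative. So $\sigma_i^M=0$ for every $M$.

Let $i\in I_1$. The representation from Claim 2 shows that $\sigma_i=1$ in a matrix algebra. This algebra embeds unitally in every II$_1$ factor, so $\sigma_i=1$ there as well.

Finally, take $I_0$ and $I_1$ to be computably inseparable. If a II$_1$ factor $M$ had a computable universal theory, then computing $\sigma_i^M$ to within $\frac13$ would separate them.
\end{proof}

\section{Miscellanea}

\subsection{Oracles for universal theories}

Because $I_0$ and $I_1$ were arbitrary, we can say exactly how much computational power is needed. Recall that an oracle has \emph{PA degree} if it computes a complete consistent extension of Peano arithmetic.

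\begin{cor}
An oracle computes the universal theory of some II$_1$ factor if and only if it has PA degree.
\end{cor}

\begin{proof}
Let $I_0$ and $I_1$ be the sentences provable and refutable in Peano arithmetic. By the theorem, the universal theory of any II$_1$ factor computes a set separating them, and every such set has PA degree.

For the converse, the class of II$_1$ factors has a computable axiomatization \cite{GH2}. By the completeness theorem for continuous logic \cite{BP}, the complete theories of II$_1$ factors form a nonempty effectively closed subset of $[0,1]^{\mathbb N}$. Every oracle of PA degree computes a point of such a set; see \cite{JS}.
\end{proof}

\subsection{Embedding problems}

Say that $M$ is \emph{computably presented} if its unit ball contains a $\|\cdot\|_2$-dense sequence whose joint moments are computable. Examples are $\cR$ and the group factors of groups with solvable word problem. The following was proved for $M=\cR$ in \cite{GH3}. When $T$ is the theory of II$_1$ factors, it is proved in \cite{AM}.

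\begin{cor}
Let $M$ be a computably presented II$_1$ factor, and let $T$ be a computably enumerable theory true in $M$. Then some separable II$_1$ factor satisfying $T$ does not embed in $M^\cU$.
\end{cor}

\begin{proof}
Suppose otherwise. For each universal sentence $\sigma$, the value $\sigma^M$ is then the supremum of $\sigma^N$ over all II$_1$ factors $N$ satisfying $T$. The completeness theorem lets us approximate this supremum from above, and the presentation lets us approximate $\sigma^M$ from below. So the universal theory of $M$ is computable, contrary to the theorem.
\end{proof}

\subsection{Beyond the center}

Theorem \ref{center} describes all of $A$ when $A$ is abelian. In general it describes only $Z(A)$. The proof depends on the exact relation $\preceq$, which does not distinguish equivalent projections, so it says nothing about the noncommutative part of $A$. For matrix algebras, the following question has a positive answer by \cite{ALT}. We do not know the answer in general.

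\begin{question}
Let $\vec u$ be a tuple of unitaries with spectral gap in an ultraproduct $\prod_\cU M_n$ of II$_1$ factors. Are there von Neumann subalgebras $A_n\subseteq M_n$ with $C(\vec u)=\prod_\cU A_n$?
\end{question}

\begin{thebibliography}{99}

\bibitem{ALT} V. Alekseev, J. Liu and A. Thom, \emph{Spectral gap, internality of relative commutants, and non-hyperlinear groups}, arXiv:2609.37761.

\bibitem{AM} J. Arulseelan and A. Manzoor, \emph{The universal theory of locally universal tracial von Neumann algebras is not computable}, preprint, 2025.

\bibitem{BCHKS} M. Bellare, D. Coppersmith, J. H\aa stad, M. Kiwi and M. Sudan, \emph{Linearity testing in characteristic two}, IEEE Trans. Inform. Theory 42 (1996).

\bibitem{BP} I. Ben Yaacov and A. P. Pedersen, \emph{A proof of completeness for continuous first-order logic}, J. Symbolic Logic 75 (2010).

\bibitem{BLR} M. Blum, M. Luby and R. Rubinfeld, \emph{Self-testing/correcting with applications to numerical problems}, J. Comput. System Sci. 47 (1993).

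\bibitem{BCI} R. Boutonnet, I. Chifan and A. Ioana, \emph{II$_1$ factors with nonisomorphic ultrapowers}, Duke Math. J. 166 (2017).

\bibitem{Co} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

\bibitem{dC} Y. de Cornulier, \emph{Finitely presentable, non-Hopfian groups with Kazhdan's property (T) and infinite outer automorphism group}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem{Ek} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974).

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010).

\bibitem{FHS} I. Farah, B. Hart and D. Sherman, \emph{Model theory of operator algebras III: elementary equivalence and II$_1$ factors}, Bull. Lond. Math. Soc. 46 (2014).

\bibitem{GH2} I. Goldbring and B. Hart, \emph{Computability and the Connes embedding problem}, Bull. Symb. Log. 22 (2016).

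\bibitem{GH1} I. Goldbring and B. Hart, \emph{On the theories of McDuff's II$_1$ factors}, Int. Math. Res. Not. (2017).

\bibitem{GH3} I. Goldbring and B. Hart, \emph{The universal theory of the hyperfinite II$_1$ factor is not computable}, Bull. Symb. Log. 30 (2024).

\bibitem{Gu} Yu. Gurevich, \emph{The word problem for certain classes of semigroups}, Algebra i Logika 5 (1966).

\bibitem{Ha} U. Haagerup, \emph{The Grothendieck inequality for bilinear forms on C$^*$-algebras}, Adv. Math. 56 (1985).

\bibitem{JNVWY} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem{JS} C. Jockusch and R. Soare, \emph{$\Pi^0_1$ classes and degrees of theories}, Trans. Amer. Math. Soc. 173 (1972).

\bibitem{Ka} M. Kassabov, \emph{Universal lattices and unbounded rank expanders}, Invent. Math. 170 (2007).

\bibitem{Kun} G. Kun, \emph{On sofic approximations of property (T) groups}, preprint, 2016.

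\bibitem{KT} G. Kun and A. Thom, \emph{Inapproximability of actions and Kazhdan's property (T)}, preprint, 2019.

\bibitem{Lin} J. Lin, \emph{$\mathrm{MIP}^{\mathrm{co}}=\mathrm{coRE}$}, preprint, 2025.

\bibitem{Post} E. Post, \emph{Recursive unsolvability of a problem of Thue}, J. Symbolic Logic 12 (1947).

\bibitem{Th} A. Thom, \emph{Examples of hyperlinear groups without factorization property}, Groups Geom. Dyn. 4 (2010).

\end{thebibliography}

\end{document}
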